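\documentclass[reqno,a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb R}
\renewcommand{\H}{\mathcal H}
\newcommand{\M}{\mathcal M}
\newcommand{\C}{\mathcal C}
\newcommand{\D}{\mathcal D}
\newcommand{\K}{\mathscr K}
\newcommand{\A}{\mathscr A}
\newcommand{\e}{\varepsilon}
\newcommand{\p}{\partial}
\newcommand{\BMO}{\mathrm{BMO}}

\begin{document}

\title[Calder\'on--Zygmund estimates for nonlocal equations]{Calder\'on--Zygmund estimates\\ for fully nonlinear nonlocal equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the fully nonlinear nonlocal equation
$$
\sup_{K\in\A}L_Ku-\p_tu=f\qquad\text{in }Q_1,
$$
where the $L_K$ are integro-differential operators of order $\sigma\in(0,2)$ whose kernels are even, measurable, and comparable to that of the fractional Laplacian.

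Our main result is a Calder\'on--Zygmund estimate: if $f$ is bounded, then $\p_tu$ and $(-\Delta)^{\sigma/2}u$ are locally in $\BMO$, hence in $L^p$ for all $p<\infty$. The proof starts from the idea, due to Figalli and Shahgholian, of approximating $u$ at every scale by a regular function that also solves the equation.

We then show that the $L^\infty$ norm of $f$ cannot be replaced by an $L^p$ norm with $p<\infty$. In fact the Aleksandrov--Bakelman--Pucci estimate is false in this class of equations, even for smooth radial kernels, and so is the analogue of Lin's $W^{2,\e}$ estimate.
\end{abstract}

\maketitle

\section{Introduction and main results}

\subsection{Setting of the problem}
Fix $\sigma\in(0,2)$. For $X=(x,t)\in\R^{n+1}$ we set $Q_r(X):=B_r(x)\times(t-r^\sigma,t+r^\sigma)$ and $Q_r:=Q_r(0)$. We write $\omega(y):=|y|^{-n-\sigma}$ and
$$
\delta u(X,y):=u(x+y,t)+u(x-y,t)-2u(x,t),\qquad L_Ku(X):=\int_{\R^n}\delta u(X,y)K(y)\,dy .
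$$
The operator $\Delta^{\sigma/2}:=L_\omega$ is a negative multiple of $(-\Delta)^{\sigma/2}$.

We are interested in bounded continuous functions $u:\R^n\times(-1,1)\to\R$ such that
\begin{equation}\label{eq:main}
-M\le \H(u)\le M\quad\text{in }Q_1,\qquad \H(u):=Iu-\p_tu,
\end{equation}
in the viscosity sense \cite{CS1,CD}. Our hypotheses are the following.
\begin{enumerate}
\item[(H0)] $0<\lambda\le\Lambda$, and $\K$ is the set of even measurable kernels with $\lambda\omega\le K\le\Lambda\omega$.
\item[(H1)] $Iu=\sup_{K\in\A}L_Ku$ for some nonempty set $\A\subset\K$.
\end{enumerate}
The class $\K$ is the one of Caffarelli and Silvestre \cite{CS1}, and its extremal operators are $\M^+:=\sup_{\K}L_K$ and $\M^-:=\inf_{\K}L_K$. Problem \eqref{eq:main} contains the equations $\H(u)=f$ with $f$ bounded, the Bellman equations $\p_tu=\sup_{K}(L_Ku+c_K(x,t))$ with uniformly bounded costs, and their elliptic versions. Infima are reduced to suprema by changing the sign of $u$.

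For second order convex equations, a right hand side in $L^p$, with $p$ large, gives second derivatives in $L^p$ \cite{Ca,Wa}. There is an endpoint estimate in $\BMO$ \cite{CH,FS}, and linear equations with measurable coefficients have a $W^{2,\e}$ estimate \cite{Li}. All these results rest on the Aleksandrov--Bakelman--Pucci (ABP) estimate.

For nonlocal equations the H\"older and Schauder theories are well developed \cite{CS1,CS2,CD,Se,DZ}, but the Calder\'on--Zygmund theory is not. Linear translation invariant equations were treated by Dong and Kim \cite{DK}. For kernels of the special form $(A(x)y\cdot y)|y|^{-n-\sigma-2}$, Guillen and Schwab \cite{GS} proved an ABP estimate, Yu \cite{Yu} a $W^{\sigma,\e}$ estimate, and Kitano \cite{Ki} $W^{\sigma,p}$ estimates. In the class $\K$, the ABP estimate of \cite{CS1} involves a Riemann sum of the right hand side rather than its integral. Whether an integral version holds is a well-known question, see \cite{GS}. For bounded right hand sides, the best result we know is that of Dong and Zhang \cite{DZ}: solutions are $C^\sigma$ in space (Zygmund if $\sigma=1$) and Zygmund in time. Such regularity does not imply that $\Delta^{\sigma/2}u$ or $\p_tu$ is a function.

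\subsection{Main results}
Let $\mathscr D:=\{\p_t\}\cup\{L_K:K\in\K\}$, and define $\BMO$ by means of the cylinders $Q_r(X)$. A constant is called universal if it depends only on $n,\sigma,\lambda,\Lambda$.

\begin{theorem}[Interior $\BMO$ and $L^p$ estimates]\label{thm:bmo}
Assume (H0)--(H1), and let $u$ be a bounded continuous viscosity solution of \eqref{eq:main}. Then, for every $\D\in\mathscr D$, the distribution $\D u$ is a function in $Q_{1/2}$, and
$$
[\D u]_{\BMO(Q_{1/2})}+\sup_{1\le p<\infty}\frac1p\|\D u\|_{L^p(Q_{1/2})}\le C\big(\|u\|_\infty+M\big)
$$
with $C$ universal.
\end{theorem}

In particular, bounded solutions of $Iu=f\in L^\infty(B_1)$ belong locally to the Bessel potential space $H^{\sigma,p}$ for all $p<\infty$. To our knowledge this is new even for $I=\M^+$.

In the second order theory one would next replace $M$ by the $L^p$ norm of the right hand side. Here this is impossible, already for time-independent functions, and smoothness of the kernels does not help. Set
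$$
\A_*:=\big\{a(\log|y|)\,\omega(y):\ a\in C^2(\R),\ \lambda\le a\le\Lambda,\ |a'|+|a''|\le1\big\},\qquad I_*:=\sup_{K\in\A_*}L_K .
$$
We denote by $C_b^\infty$ the smooth functions that are bounded together with all their derivatives.

\begin{theorem}[Failure of the ABP estimate]\label{thm:abp}
Let $\lambda<\Lambda$, and let $I=\M^+$ or $I=I_*$. Suppose that $u_0\in C_b^\infty(\R^n)$ satisfies $-A<Iu_0<0$ in $\overline{B_1}$. Then there are functions $u_j\in u_0+C_c^\infty(B_1)$, converging uniformly to $u_0$, such that
$$
-A<Iu_j<0\ \text{ in }\overline{B_1},\qquad \|Iu_j\|_{L^p(B_1)}\to0\quad\forall\,p<\infty .
$$
Moreover:
\begin{enumerate}
\item[(a)] There are $w_j\in C_b^\infty(\R^n)$ and $E_j\subset B_1$ such that $Iw_j\ge-\chi_{E_j}$ in $B_1$, $w_j\le0$ outside $B_1$, and $|E_j|\to0$, but $\liminf_j w_j(0)>0$.
\item[(b)] There is a universal $q<\infty$ such that for no $p<\infty$ and $C<\infty$ does
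\begin{equation}\label{eq:false}
\|\Delta^{\sigma/2}u\|_{L^q(B_{1/2})}\le C\big(\|u\|_\infty+\|Iu\|_{L^p(B_1)}\big)
\end{equation}
hold for all $u\in C_b^\infty(\R^n)$.
\end{enumerate}
\end{theorem}

Our last result shows that uniform ellipticity alone gives no integrability at all.

\begin{theorem}[Failure of the $W^{\sigma,\e}$ estimate]\label{thm:lin}
Let $\lambda<\Lambda$ and $T,\e>0$. There are $u\in C_c^\infty(\R^n)$ with $|u|\le1$, and kernels $K(x,\cdot)\in\A_*$ depending continuously on $x$, such that
$$
\int_{\R^n}\delta u(x,y)K(x,y)\,dy=0\ \text{ in }B_1,\qquad \big|\{x\in B_1:|\Delta^{\sigma/2}u(x)|\le T\}\big|\le\e .
$$
\end{theorem}

The idea behind Theorem \ref{thm:bmo} comes from the appendix of \cite{FS}. There, a solution with bounded right hand side is approximated in each $Q_r$, up to an error $Cr^2$, by a polynomial $P_r$ \emph{that itself solves the equation}. The $\BMO$ bound then follows from the $W^{2,p}$ estimate for $u-P_r$. We keep the first step, with solutions $v_r$ of a penalized equation in place of the polynomials. The second step has no counterpart, by Theorem \ref{thm:abp}. Instead, we use the equation for $v_r$ to select, for each cylinder, one linear operator for which $u-v_r$ is a supersolution up to a bounded error. This gives an $L^1$ bound, which the John--Nirenberg inequality turns into a sublinear inequality for the $\BMO$ seminorm.

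Two ingredients of this argument are borrowed. Deriving an $L^1$ bound from a one-sided inequality, and changing kernel by Plancherel's identity, are devices from \cite{CS2}. Treating bounded data by interpolation with Schauder estimates goes back to \cite{DZ}. The counterexamples are built by adding faster and faster oscillations, as in convex integration, with amplitudes chosen multiplicatively, as in Riesz products or in Kelly's betting rule. They use kernels that vary from scale to scale, and say nothing about kernels homogeneous in $y$. Also, we do not track the constants as $\sigma\to2$.

Section \ref{sec:bmo} contains the proof of Theorem \ref{thm:bmo}. In Section \ref{sec:osc} we compute the effect of one fast oscillation, and we iterate it in Sections \ref{sec:abp} and \ref{sec:lin}. The penalized equation is solved in the appendix.

\section{Proof of Theorem \ref{thm:bmo}}\label{sec:bmo}

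\subsection{Notation and known estimates}
The rescaling $u\mapsto r^{-\sigma}u(rx,r^\sigma t)$ replaces a kernel $K$ by $r^{n+\sigma}K(r\,\cdot)$, so it preserves $\K$ and (H1). We use it freely. For $0<\alpha<\min\{1,\sigma\}$ and noninteger $\gamma\in(0,2)$ set
$$
[g]_\alpha:=\sup\frac{|g(x,t)-g(x',t')|}{|x-x'|^\alpha+|t-t'|^{\alpha/\sigma}},\qquad
[v]^x_\gamma:=\sup_t\,[v(\cdot,t)]_{C^\gamma(\R^n)},
$$
and $[v]_{\sigma+\alpha}:=[v]^x_{\sigma+\alpha}+[\p_tv]_\alpha$. An additional subscript indicates restriction to a cylinder. Let $\C$ be the space of bounded functions on $\R^{n+1}$ with $[v]_{\sigma+\alpha}<\infty$. By interpolation, this is the usual parabolic H\"older space of order $\sigma+\alpha$.

We need two known results. The first is the H\"older estimate of Chang-Lara and D\'avila \cite{CD} (see \cite{CS1} for the elliptic case).

\smallskip
\noindent(A) \emph{There are universal $\alpha_0,C>0$ such that $[w]_{\alpha_0;Q_{1/2}}\le C$ whenever $|w|\le1$ in $\R^{n+1}$, and $\M^+w-\p_tw\ge-1$ and $\M^-w-\p_tw\le1$ in $Q_1$.}
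\smallskip

The second is a special case of the Schauder estimate of Dong and Zhang \cite[Theorem 1.1]{DZ} (see Serra \cite{Se} for the elliptic case).

\smallskip
\noindent(B) \emph{There is a universal $\hat\alpha>0$ such that, if $\alpha<\hat\alpha$ and $\sigma+\alpha$ is not an integer, then for every $I$ as in (H1) and every $v\in\C$,
$$
[v]_{\sigma+\alpha;\,Q_{1/2}\cap\{t<0\}}\le C\big(\|v\|_\infty+[v]_\alpha+\|\H(v)\|_\infty+[\H(v)]_\alpha\big),
$$
where $C$ depends only on $n,\sigma,\lambda,\Lambda,\alpha$.}
\smallskip

We fix once and for all $\alpha<\min\{\alpha_0,\hat\alpha,1,\sigma,2-\sigma\}$ with $\sigma+\alpha\ne1$, and two exponents
$$
(\sigma-1)_+<\beta<\beta'<\min\{1,\sigma\}.
$$
Apply (B) to $R^{-\sigma-\alpha}v(Rx,t_0+R^\sigma t)$, and let first $R\to\infty$ and then $t_0\to\infty$. This gives
\begin{equation}\label{eq:sch}
[v]_{\sigma+\alpha}\le C[\H(v)]_\alpha\qquad\forall\,v\in\C .
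\end{equation}

We also record two elementary bounds. First, for $v\in\C$,
\begin{equation}\label{eq:hol}
\int|\delta v(X,y)-\delta v(X',y)|\,\omega(y)\,dy\le C[v]_{\sigma+\alpha}\big(|x-x'|^\alpha+|t-t'|^{\alpha/\sigma}\big).
\end{equation}
To see this, vary one variable at a time and let $h=|x-x'|$ or $h=|t-t'|^{1/\sigma}$. For $|y|\le h$ use $|\delta v|\le C[v]_{\sigma+\alpha}|y|^{\sigma+\alpha}$. For $|y|>h$, the difference is at most $C[v]_{\sigma+\alpha}$ times $h^{\sigma+\alpha}$ (space increment, $\sigma+\alpha<1$), $h|y|^{\sigma+\alpha-1}$ (space increment, $\sigma+\alpha>1$), or $h^\sigma|y|^\alpha$ (time increment). In particular $[\D v]_\alpha\le C[v]_{\sigma+\alpha}$ for all $\D\in\mathscr D$.

Second, omitting the time variable, we have the identity
\begin{equation}\label{eq:id}
\delta(\eta w)-\eta\,\delta w=\delta\eta\;w(x-y)+\big(\eta(x+y)-\eta(x)\big)\big(w(x+y)-w(x-y)\big).
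\end{equation}
Since $1+\beta>\sigma$, it follows that for every cylinder $Q$ and every $\eta\in C_c^\infty(Q)$,
\begin{equation}\label{eq:comm}
\int|\delta(\eta w)-\eta\,\delta w|\,\omega\,dy\le C_{\eta,Q}\big(\|w\|_\infty+[w]^x_{\beta;Q}\big)(1+|x|)^{-n-\sigma}.
\end{equation}
The left hand side vanishes outside the time interval of $Q$.

\subsection{Approximation at every scale}
The following lemma is proved in the appendix.

\begin{lemma}\label{lem:pen}
Let $r>0$, and let $g$ be bounded on $\R^{n+1}$ with $[g]_\alpha<\infty$. Then there is $v\in\C$ such that $\H(v)=r^{-\sigma}(v-g)$ in $\R^{n+1}$ and $\|v\|_\infty\le\|g\|_\infty$.
\end{lemma}

It provides our substitute for the polynomials of \cite{FS}.

\begin{lemma}\label{lem:app}
Let $u\in\C$ satisfy $|\H(u)|\le1$ in $\R^{n+1}$. For every $r>0$ there is $v_r\in\C$ such that
\begin{equation}\label{eq:app}
|u-v_r|\le r^\sigma,\qquad|\H(v_r)|\le1,\qquad[v_r]_{\sigma+\alpha}\le Cr^{-\alpha},
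\end{equation}
and $[u-v_r]^x_\gamma\le Cr^{\sigma-\gamma}$ for $\gamma\in\{\beta,\beta'\}$. Here $C$ is universal.
\end{lemma}

\begin{proof}
Let $v_r$ be given by Lemma \ref{lem:pen} with $g=u$, and set $w:=v_r-u$. Then
\begin{equation}\label{eq:w}
\M^+w-\p_tw\ge r^{-\sigma}w-1,\qquad\M^-w-\p_tw\le r^{-\sigma}w+1 .
\end{equation}
Take points $X_j$ with $w(X_j)\to\sup w$. Since $\p_tw$ is uniformly continuous, $\p_tw(X_j)\to0$. Since $\delta w(X_j,y)\le\min\{o(1),C|y|^{\sigma+\alpha}\}$, we also have $\limsup_j\M^+w(X_j)\le0$. Hence $w\le r^\sigma$, and in the same way $w\ge-r^\sigma$. This gives $|\H(v_r)|=r^{-\sigma}|w|\le1$.

The right hand sides in \eqref{eq:w} are now bounded by $2$. Applying (A) at scale $r$, and using $|w|\le r^\sigma$ at larger distances, we get $[w]_\alpha\le Cr^{\sigma-\alpha}$. Thus $[\H(v_r)]_\alpha\le Cr^{-\alpha}$, and \eqref{eq:sch} completes the proof of \eqref{eq:app}.

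Finally, $|v_\rho-v_{\rho/2}|\le2\rho^\sigma$ and $[v_\rho-v_{\rho/2}]^x_{\sigma+\alpha}\le C\rho^{-\alpha}$. By interpolation, $[v_\rho-v_{\rho/2}]^x_\gamma\le C\rho^{\sigma-\gamma}$. We conclude by summing over $\rho=2^{-k}r$, $k\ge0$.
\end{proof}

Writing $u=v_1+(u-v_1)$ and using the homogeneity of $\H$, we deduce in particular that
\begin{equation}\label{eq:beta}
[u]^x_{\beta'}\le C\big(\|u\|_\infty+\|\H(u)\|_\infty\big)\qquad\forall\,u\in\C .
\end{equation}

\subsection{The global estimate}
We come to the main step.

\begin{proposition}\label{prop:glob}
If $u\in\C$ and $|\H(u)|\le1$ in $\R^{n+1}$, then $[\D u]_{\BMO(\R^{n+1})}\le C$ for all $\D\in\mathscr D$, with $C$ universal.
\end{proposition}

\begin{proof}
Set $S:=\sup_{\D\in\mathscr D}[\D u]_{\BMO(\R^{n+1})}$, which is finite because $u\in\C$. We claim that, for every cylinder $Q$ and every $\D\in\mathscr D$,
\begin{equation}\label{eq:claim}
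\inf_{c\in\R}\fint_Q|\D u-c|\le C(1+S)^{2/3}.
\end{equation}
This gives $S\le C(1+S)^{2/3}$, and the proposition follows.

Since $S$ is invariant under translation and rescaling, we may take $Q=Q_1$. Let $v:=v_1$ be as in Lemma \ref{lem:app} and set $w:=u-v$. By that lemma and \eqref{eq:hol},
\begin{equation}\label{eq:vw}
\|w\|_\infty+[w]^x_\beta\le C,\qquad|\D v-\D v(0)|\le C\ \text{ in }Q_4\quad\forall\,\D\in\mathscr D .
\end{equation}

\emph{Step 1: choice of a linear operator.} Since $\H(v)(0)\ge-1$, there is $K_0\in\A$ such that $\mathcal L:=L_{K_0}-\p_t$ satisfies $\mathcal Lv(0)\ge-2$. On the other hand, $\mathcal Lu\le\H(u)\le1$ everywhere. By \eqref{eq:vw},
$$
g:=\mathcal Lw\le C\qquad\text{in }Q_4 .
$$
Let $0\le\zeta\in C_c^\infty(Q_4)$ be equal to $1$ in $Q_3$. Then
$$
\Big|\int g\,\zeta\Big|=\Big|\int w\,(L_{K_0}\zeta+\p_t\zeta)\Big|\le C .
$$
Together with the upper bound on $g$, this yields $\|g\|_{L^1(Q_3)}\le C$.

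\emph{Step 2: from $L^1$ to $L^2$.} We have $g=\mathcal Lu-\mathcal Lv$, where $[\mathcal Lu]_{\BMO}\le2S$ and $\mathcal Lv$ has bounded oscillation in $Q_3$. The mean of $g$ on $Q_3$ is bounded by Step 1. Hence the John--Nirenberg inequality gives $\|g\|_{L^4(Q_3)}\le C(1+S)$, and
$$
\|g\|_{L^2(Q_3)}\le\|g\|_{L^1(Q_3)}^{1/3}\|g\|_{L^4(Q_3)}^{2/3}\le C(1+S)^{2/3}.
$$

\emph{Step 3: change of operator.} Let $\eta\in C_c^\infty(Q_3)$ be equal to $1$ in $Q_2$. By \eqref{eq:comm} and \eqref{eq:vw}, $\|\mathcal L(\eta w)-\eta g\|_{L^2(\R^{n+1})}\le C$. The symbol of $L_K$ is $-m_K$, where
$$
m_K(\xi):=2\int(1-\cos\xi\cdot y)K(y)\,dy,\qquad0\le m_K\le\frac\Lambda\lambda\,m_{K_0}.
$$
So $m_K(\xi)$ and $|\tau|$ are both bounded by $C|m_{K_0}(\xi)+i\tau|$. By Plancherel's identity,
$$
\|\D(\eta w)\|_{L^2(\R^{n+1})}\le C\|\mathcal L(\eta w)\|_{L^2(\R^{n+1})}\le C(1+S)^{2/3}\qquad\forall\,\D\in\mathscr D .
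$$
Now write
$$
\D u-\D v(0)=\D(\eta w)+\D\big((1-\eta)w\big)+\big(\D v-\D v(0)\big).
$$
The last two terms are bounded in $Q_1$ by \eqref{eq:vw}, because $(1-\eta)w$ vanishes in $Q_2$. This proves \eqref{eq:claim}.
\end{proof}

\subsection{Localization}

\begin{lemma}\label{lem:loc}
Let $u\in\C$ satisfy $|u|\le1$ in $\R^{n+1}$ and $|\H(u)|\le1$ in $Q_{3/4}$, and let $0\le\eta\in C_c^\infty(Q_{3/4})$. Then $|\H(\eta u)|\le C$ in $\R^{n+1}$, where $C$ depends only on $\eta$ and universal quantities.
\end{lemma}

\begin{proof}
Since $\eta\ge0$, we have $\sup_{K\in\A}\eta L_Ku=\eta\,Iu$. So \eqref{eq:comm} gives
\begin{equation}\label{eq:cut}
|\H(\eta u)-\eta\H(u)|\le C_{\eta,Q}\big(\|u\|_\infty+[u]^x_{\beta;Q}\big)
\end{equation}
for any cylinder $Q$ containing the support of $\eta$. It therefore suffices to bound the finite quantity
$$
N:=\sup\big\{\rho^\beta[u]^x_{\beta;Q_{\rho/2}(Z)}:\ Q_\rho(Z)\subset Q_{3/4}\big\}
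$$
by a universal constant.

Given such a cylinder, with $Z=(z,s)$, set $\tilde u(x,t):=u(z+\rho x,s+\rho^\sigma t)$. Then $|\tilde u|\le1$, and $|\tilde\H(\tilde u)|\le1$ in $Q_1$ for the rescaled operator $\tilde\H$. Moreover $[\tilde u]^x_{\beta;Q_{3/4}}\le C(1+N)$: for nearby points use the definition of $N$, and for the others use $|\tilde u|\le1$. Fix $\eta_0\in C_c^\infty(Q_{3/4})$ with $0\le\eta_0\le1$ and $\eta_0=1$ in $Q_{1/2}$. By \eqref{eq:cut} and \eqref{eq:beta}, $[\eta_0\tilde u]^x_{\beta'}\le C(1+N)$. Interpolating with $|\eta_0\tilde u|\le1$, we get
$$
\rho^\beta[u]^x_{\beta;Q_{\rho/2}(Z)}\le[\eta_0\tilde u]^x_\beta\le C(1+N)^{\beta/\beta'}.
$$
Hence $N\le C(1+N)^{\beta/\beta'}$, and so $N\le C$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:bmo}}
We may assume that $\|u\|_\infty+M\le1$. We use only the following consequence of the definition of viscosity solution: if $\psi\in C_b^\infty$ and $u-\psi$ has a global maximum (resp.\ minimum) at $X\in Q_1$, then $\H(\psi)(X)\ge-1$ (resp.\ $\le1$).

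For $r\in(0,1)$ choose $g\in C_c^\infty(\R^{n+1})$ with $|g|\le1$ and $|g-u|\le r^\sigma$ in $Q_{7/8}$. Let $v=v^{(r)}$ be given by Lemma \ref{lem:pen}, so that $|v|\le1$. We claim that
\begin{equation}\label{eq:visc}
|u-v|\le Cr^\sigma\quad\text{and}\quad|\H(v)|\le C\qquad\text{in }Q_{3/4}.
\end{equation}
Let $\zeta\in C_c^\infty(Q_{7/8})$ satisfy $0\le\zeta\le1$ and $\zeta=1$ in $Q_{3/4}$, and let $v_\e$ be a mollification of $v$. By \eqref{eq:hol}, $\H(v_\e)\to\H(v)$ uniformly. Set $\psi:=v_\e+2(1-\zeta)$. Then $u-\psi\le0$ outside the support of $\zeta$. So, if the supremum of $u-\psi$ is positive, it is attained at some $X\in Q_{7/8}$, and
$$
-1\le\H(\psi)(X)\le r^{-\sigma}(v-g)(X)+C+o(1)\qquad\text{as }\e\to0 .
$$
It follows that $\sup(u-\psi)\le Cr^\sigma+o(1)$, whence $u-v\le Cr^\sigma$ in $Q_{3/4}$. The lower bound is obtained with $v_\e-2(1-\zeta)$. The bound on $\H(v)$ then follows from the equation for $v$, and \eqref{eq:visc} is proved.

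Fix $\eta\in C_c^\infty(Q_{3/4})$ with $0\le\eta\le1$ and $\eta=1$ in $Q_{5/8}$, and set $U_r:=\eta v^{(r)}$. By \eqref{eq:visc}, Lemma \ref{lem:loc} and Proposition \ref{prop:glob},
$$
[\D U_r]_{\BMO(\R^{n+1})}\le C .
$$
Since $|U_r|\le1$, the integral of $\D U_r$ against a fixed bump function is bounded. Hence so is its mean on $Q_1$, and the John--Nirenberg inequality gives $\|\D U_r\|_{L^p(Q_1)}\le Cp$ for all $p\ge1$.

As $r\to0$, $U_r\to\eta u$ uniformly. So $\D U_r\to\D(\eta u)$ weakly in $L^2_{\rm loc}$, and both bounds pass to the limit. Finally, $|\D((1-\eta)u)|\le C$ in $Q_{1/2}$. This proves the theorem.\qed

\section{Fast oscillations}\label{sec:osc}

From now on functions do not depend on time, $\lambda<\Lambda$, and $I$ is either $\M^+$ or $I_*$. Accordingly, $\A=\K$ or $\A=\A_*$. Set
$$
\Phi(s):=\Lambda s^+-\lambda s^-,\qquad\kappa:=2\int(1-\cos y_1)\,\omega(y)\,dy .
$$
The next lemma says that $I$ is additive on well separated scales. This has no analogue for second order operators.

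\begin{lemma}\label{lem:osc}
Let $u\in C_b^\infty(\R^n)$ and $b\in C_c^\infty(\R^n)$, and set
$$
h_\rho(x):=b(x)\cos(x_1/\rho),\qquad\phi_\rho:=-\kappa^{-1}\rho^\sigma h_\rho .
$$
Then, uniformly in $\R^n$ as $\rho\to0$,
$$
I(u+\phi_\rho)=Iu+\Phi(h_\rho)+o(1),\qquad\Delta^{\sigma/2}\phi_\rho=h_\rho+o(1).
$$
\end{lemma}

\begin{proof}
Apply \eqref{eq:id} with $\eta=b$ and $w=\cos(x_1/\rho)$. We get
$$
\delta\phi_\rho(x,y)=h_\rho(x)k_\rho(y)+R_\rho(x,y),\qquad k_\rho(y):=2\kappa^{-1}\rho^\sigma\big(1-\cos(y_1/\rho)\big),
$$
where $|R_\rho|\le C\rho^\sigma\min\{|y|,1\}\min\{|y|/\rho,1\}$. Thus $\int|R_\rho|\,\omega\,dy\to0$ uniformly in $x$. Moreover
\begin{equation}\label{eq:k}
k_\rho\ge0,\qquad\int k_\rho\,\omega=1,\qquad\int_{|y|>\rho^{1/2}}k_\rho\,\omega\le C\rho^{\sigma/2}.
\end{equation}
This proves the formula for $\Delta^{\sigma/2}\phi_\rho$. It also shows that $L_K\phi_\rho\le\Phi(h_\rho)+o(1)$ uniformly in $K\in\K$, which is the upper bound for $I(u+\phi_\rho)$.

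For the lower bound, fix $x$ and $K\in\A$. Let $c:=\Lambda$ if $h_\rho(x)\ge0$ and $c:=\lambda$ otherwise, so that $c\,h_\rho(x)=\Phi(h_\rho(x))$. Set $\e_\rho:=|\log\rho|^{-1/2}$, and choose a smooth $\theta:\R\to[0,1-\e_\rho]$ such that
$$
\theta=0\ \text{ on }(-\infty,\tfrac12\log\rho],\qquad\theta=1-\e_\rho\ \text{ on }[\tfrac14\log\rho,\infty),\qquad|\theta'|+|\theta''|\le\frac C{|\log\rho|}.
$$
Define $\tilde K:=c\,\omega+\theta(\log|y|)(K-c\,\omega)\in\K$. If $K=a(\log|y|)\omega\in\A_*$, then the profile $\tilde a=c+\theta(a-c)$ satisfies
$$
|\tilde a'|+|\tilde a''|\le1-\e_\rho+C/|\log\rho|\le1
$$
for small $\rho$. So $\tilde K\in\A$ in both cases. By \eqref{eq:k}, $L_{\tilde K}\phi_\rho(x)=c\,h_\rho(x)+o(1)$. Also,
$$
|L_{\tilde K}u-L_Ku|(x)\le\Lambda\int_{|y|<\rho^{1/4}}|\delta u|\,\omega+\Lambda\e_\rho\int|\delta u|\,\omega=o(1).
$$
The errors are uniform in $x$ and $K$, so we conclude by taking the supremum over $K\in\A$.
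\end{proof}

The function $\Phi(b\cos s)$ has positive mean in $s$. We exploit this through the following inequality. Set
$$
\mu:=\frac{\Lambda-\lambda}{2\pi},\qquad\nu:=\frac\mu{2\Lambda^2},
$$
and note that $\Lambda\nu\le1/2$.

\begin{lemma}\label{lem:bet}
If $Y>0$ and $0\le b\le\nu Y$, then
$$
\fint_0^{2\pi}\frac{ds}{Y+\Phi(b\cos s)}\le\frac1Y-\mu\frac b{Y^2}.
$$
\end{lemma}

\begin{proof}
We have $|\Phi(b\cos s)|\le\Lambda b\le Y/2$, and the mean of $\Phi(b\cos s)$ is $2\mu b$. Since $(1+z)^{-1}\le1-z+2z^2$ for $|z|\le1/2$, the left hand side is at most
$$
\frac1Y-\frac{2\mu b}{Y^2}+\frac{2\Lambda^2b^2}{Y^3}.
$$
It remains to observe that $2\Lambda^2b/Y\le\mu$.
\end{proof}

We shall combine these lemmas with periodic averaging: if $G(x,s)$ is continuous on $\overline{B_1}\times\R$ and $2\pi$-periodic in $s$, then
\begin{equation}\label{eq:avg}
\lim_{\rho\to0}\int_{B_1}G(x,x_1/\rho)\,dx=\int_{B_1}\fint_0^{2\pi}G(x,s)\,ds\,dx .
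\end{equation}

\section{Proof of Theorem \ref{thm:abp}}\label{sec:abp}

\subsection{Construction of the sequence}
Call $u\in u_0+C_c^\infty(B_1)$ admissible if the continuous function $Y:=Iu+A$ satisfies $0<Y<A$ in $\overline{B_1}$. For such $u$ set
$$
J(u):=\int_{B_1}\Big(\frac1Y-\frac1A\Big)>0 .
$$
Since $\min\{Y,A-Y\}\ge Y(A-Y)/A$, we have $\min\{Y,A-Y\}/Y^2\ge1/Y-1/A$. So we can choose $b\in C_c^\infty(B_1)$ with
$$
0\le b\le\nu\min\{Y,A-Y\},\qquad\int_{B_1}\frac b{Y^2}\ge\frac\nu2J(u).
$$
Then $|\Phi(h_\rho)|\le\frac12\min\{Y,A-Y\}$, and by Lemma \ref{lem:osc} the function $u+\phi_\rho$ is admissible for small $\rho$. Furthermore, by Lemma \ref{lem:osc}, \eqref{eq:avg} and Lemma \ref{lem:bet},
$$
\lim_{\rho\to0}J(u+\phi_\rho)\le J(u)-\mu\int_{B_1}\frac b{Y^2}\le\Big(1-\frac{\mu\nu}2\Big)J(u).
$$
Thus every admissible $u$ has admissible perturbations, arbitrarily small in the uniform norm, that reduce $J$ by the factor $1-\mu\nu/4$.

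Starting from $u_0$ and repeating this finitely many times, we obtain an admissible $u_j$ with $\|u_j-u_0\|_\infty\le1/j$ and $J(u_j)\le1/j$. Since $|Iu|=A-Y\le A^2(1/Y-1/A)$ for admissible $u$, we get $Iu_j\to0$ in $L^1(B_1)$. As $|Iu_j|\le A$, the convergence holds in every $L^p(B_1)$ with $p<\infty$.

\subsection{Proof of (a)}
Let $u_0(x):=1-\varphi(|x|^2)$, where $\varphi$ is smooth, nondecreasing, eventually constant, and $\varphi(s)=s$ for $s\le9$. Let $|x|\le1$. For $|y|\le2$ we have $\delta u_0(x,y)=-2|y|^2$. For $|y|>2$ we have $u_0(x\pm y)\le0\le u_0(x)$. Hence $-A<Iu_0\le-c<0$ in $\overline{B_1}$ for some $A$ and $c$.

Let $u_j$ be as above and set
$$
w_j:=\frac1A\Big(u_j-\frac{u_0}2\Big),\qquad E_j:=\{x\in B_1:Iu_j<-c/2\}.
$$
Then $|E_j|\to0$, $w_j\le0$ outside $B_1$, and $w_j(0)\to1/(2A)$. Since $I$ is subadditive and positively homogeneous,
$$
A\,Iw_j\ge Iu_j-\tfrac12Iu_0\ge-A\chi_{E_j}\qquad\text{in }B_1 .
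$$

\subsection{Proof of (b)}
For $\gamma\in[\sigma/2,\sigma)$ and $\e\in(0,1)$, set $\ell(x):=(\e^2+|x|^2)^{1/2}$ and $W_\e:=\ell^\gamma$. Given $x$, let $e:=(x,\e)/\ell$, a unit vector of $\R^{n+1}$. Then
$$
\delta W_\e(x,\ell y)=\ell^\gamma\big(|e+(y,0)|^\gamma+|e-(y,0)|^\gamma-2\big).
$$
The expression in parentheses is bounded in absolute value by $C|y|^2$ for $|y|\le4$, and is at least $c|y|^\gamma$ for $|y|\ge4$. The constants do not depend on $e$ or $\gamma$. Therefore
$$
\M^+(-W_\e)\le\ell^{\gamma-\sigma}\Big(C-\frac c{\sigma-\gamma}\Big).
$$
Fix a universal $\gamma>\sigma-1$ for which the right hand side is at most $-2\ell^{\gamma-\sigma}$.

Let $U_\e:=-\zeta(x/R)W_\e$, where $\zeta\in C_c^\infty(B_2)$ equals $1$ in $B_1$. This truncation changes $\M^+$ by at most $CR^{\gamma-\sigma}$ in $\overline{B_1}$. So, for a large $R$ independent of $\e$,
$$
\lambda\Delta^{\sigma/2}U_\e\le IU_\e\le\M^+U_\e\le-\ell^{\gamma-\sigma}\ \text{ in }\overline{B_1},\qquad\|U_\e\|_\infty\le C .
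$$
With $q:=n/(\sigma-\gamma)>1$, it follows that $\|\Delta^{\sigma/2}U_\e\|_{L^q(B_{1/2})}\to\infty$ as $\e\to0$.

Suppose that \eqref{eq:false} holds for some $p<\infty$. Apply it to the functions $u_j$ constructed from $u_0=U_\e$. Since $\Delta^{\sigma/2}u_j\to\Delta^{\sigma/2}U_\e$ in the sense of distributions, we get $\|\Delta^{\sigma/2}U_\e\|_{L^q(B_{1/2})}\le C\|U_\e\|_\infty\le C$ for every $\e$. This is a contradiction.\qed

\section{Proof of Theorem \ref{thm:lin}}\label{sec:lin}

Now call $u\in C_c^\infty(\R^n)$ admissible if $\|u\|_\infty<1$ and both functions $Y^\pm:=I_*(\pm u)$ are positive in $\overline{B_1}$.

Admissible functions exist. Take $0\le\psi\in C_c^\infty(B_1)$ with $\int\psi=1$, and set
$$
u_0(x):=R^{n+\sigma}\psi(x-Re_1)-R^{2(n+\sigma)}\psi(x-R^2e_1).
$$
For $K=a(\log|y|)\omega\in\A_*$ we have $L_Ku_0=2a(\log R)-2a(2\log R)+o(1)$ as $R\to\infty$, uniformly in $\overline{B_1}$ and in $K$. For large $R$, the pair $(a(\log R),a(2\log R))$ can be made equal to either $(\Lambda,\lambda)$ or $(\lambda,\Lambda)$. So a small multiple of $u_0$ is admissible.

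For admissible $u$ set
$$
Y:=\min\{Y^+,Y^-\},\qquad J(u):=\int_{B_1}\Big(\frac1{Y^+}+\frac1{Y^-}\Big).
$$
Let $b\in C_c^\infty(B_1)$ satisfy $0\le b\le\nu Y$. By Lemma \ref{lem:osc}, applied to $(u,b)$ and to $(-u,-b)$, the function $u+\phi_\rho$ is admissible for small $\rho$. By \eqref{eq:avg} and Lemma \ref{lem:bet},
$$
\lim_{\rho\to0}J(u+\phi_\rho)\le J(u)-\mu\int_{B_1}\frac b{Y^2}.
$$
Since $\int_{B_1}1/Y\ge J(u)/2$, we can choose $b$ so that the last integral is at least $\nu J(u)/4$. Iterating, for any $\eta>0$ we find an admissible $u$ with $J(u)\le\eta$.

We add one more oscillation, choosing $b\le\nu Y$ such that $b\ge\nu Y/2$ in $B_1$ outside a set of measure $\eta$. By Lemma \ref{lem:osc},
$$
\Delta^{\sigma/2}(u+\phi_\rho)=\Delta^{\sigma/2}u+b\cos(x_1/\rho)+o(1).
$$
For any $c\in\R$ and $b>0$, the set $\{s\in[0,2\pi]:|c+b\cos s|\le3T\}$ has measure at most $C\sqrt{T/b}$. Apply \eqref{eq:avg} with a continuous cutoff that equals $1$ on $[-2T,2T]$ and vanishes outside $[-3T,3T]$. We obtain
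$$
\limsup_{\rho\to0}\big|\{x\in B_1:|\Delta^{\sigma/2}(u+\phi_\rho)|\le T\}\big|\le\eta+C\int_{B_1}\sqrt{T/Y}\le\eta+C\sqrt{T\eta}.
$$
This is less than $\e$ when $\eta$ is small. We fix $\rho$ small and rename $u+\phi_\rho$ as $u$.

It remains to find the linear equation. Since $u$ is admissible, each point of $\overline{B_1}$ has a neighborhood on which $L_{K^+}u>0>L_{K^-}u$ for some $K^\pm\in\A_*$. The class $\A_*$ is convex, so a partition of unity gives kernels $K^\pm(x,\cdot)\in\A_*$, continuous in $x$, with the same sign properties in all of $\overline{B_1}$. At each $x$, exactly one convex combination of $K^+(x,\cdot)$ and $K^-(x,\cdot)$ annihilates $u$ at $x$. Its coefficients are continuous in $x$, and we take it as $K(x,\cdot)$.\qed

\section{Appendix: the penalized equation}

We prove Lemma \ref{lem:pen}. By scaling we may take $r=1$. For $\tau>0$, let $I^\tau$ be obtained from $I$ by replacing every kernel with $\lambda\omega$ inside $B_\tau$. This operator still satisfies (H1). With $N:=2\Lambda\int_{|y|>\tau}\omega$ we can write
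$$
I^\tau v=\lambda\Delta^{\sigma/2}v+Pv-Nv,\qquad Pv:=Nv+\sup_{K\in\A}\int_{|y|>\tau}\delta v\,(K-\lambda\omega)\,dy .
$$
The map $P$ is a supremum of convolutions with nonnegative measures of mass $N$. Hence it is $N$-Lipschitz in $L^\infty$, $P0=0$, and $[Pv]_\alpha\le N[v]_\alpha$.

Let $p_s$ be the heat kernel of $\lambda\Delta^{\sigma/2}$, and set
$$
\mathcal Rf(x,t):=\int_0^\infty e^{-(N+1)s}\big(p_s*f(\cdot,t-s)\big)(x)\,ds .
$$
This is the convolution with a nonnegative kernel of mass $1/(N+1)$, and it inverts $N+1+\p_t-\lambda\Delta^{\sigma/2}$ on $C_b^\infty$. If $f$ is bounded and $[f]_\alpha<\infty$, we apply \eqref{eq:sch}, with $I=\lambda\Delta^{\sigma/2}$, to the mollifications of $\mathcal Rf$. We find that $\mathcal Rf\in\C$ and that it solves the same equation.

The map $v\mapsto\mathcal R(Pv+g)$ is a contraction in $L^\infty$, with ratio $N/(N+1)$. It preserves the closed set
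$$
\big\{v:\ \|v\|_\infty\le\|g\|_\infty,\ [v]_\alpha\le[g]_\alpha\big\}.
$$
Its fixed point $v^\tau$ belongs to $\C$ and solves $I^\tau v^\tau-\p_tv^\tau=v^\tau-g$. By \eqref{eq:sch}, $[v^\tau]_{\sigma+\alpha}\le C[g]_\alpha$ with $C$ independent of $\tau$.

Along a sequence $\tau\to0$, the functions $v^\tau$ and $\p_tv^\tau$ converge locally uniformly to $v\in\C$ and $\p_tv$. Since $|\delta v^\tau|\le C\min\{|y|^{\sigma+\alpha},1\}$, dominated convergence gives
$$
|I^\tau v^\tau-Iv|\le C\tau^\alpha+\Lambda\int|\delta(v^\tau-v)|\,\omega\,dy\to0
$$
at every point. Thus $\H(v)=v-g$ and $\|v\|_\infty\le\|g\|_\infty$.\qed

\end{document}
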